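# The scaling limit of the Lupu–Werner pseudo-metric on bordered Riemann surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lupu and Werner defined a pseudo-metric on a metric graph from the local time at zero of the Gaussian free field. They proved a Lévy identity and an exact distance formula for it, and conjectured that it has a conformally invariant scaling limit in dimension two. We prove this for Dirichlet boundary conditions, with each boundary component counted as one point, on every compact bordered Riemann surface and in finitely connected plane domains. The pseudo-metric converges in probability to a metric on the clusters of the critical Brownian loop soup. The limit is determined by the clusters and satisfies the conjectured extremal distance formula. In simply connected domains the Lévy transform also converges in probability, and the distances to the boundary are the Werner–Wu labels of CLE₄. The main tool is a uniqueness theorem, proved by differentiating the collision time of two growing balls.

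## 1. Introduction

### 1.1 Previous results

Let $\phi$ be the Gaussian free field (GFF) on a finite metric graph, with zero boundary values on a set $A$. Let $\delta(x,y)$ be the infimum, over paths from $x$ to $y$, of the local time at zero of $\phi$ along the path. For these boundary values, the two main results of Lupu and Werner [LW, Proposition 1 and §3.1] are as follows.

* **(LW1)** The field $\psi=|\phi|-\delta(\cdot,A)$ is again a GFF. The ball $\{\delta(\cdot,A)\le t\}$ is its first passage set of level $-t$, that is, the set of points joined to $A$ by a path on which $\psi\ge -t$.
* **(LW2)** If $A=A_1\sqcup A_2$, then $\mathbb P(\delta(A_1,A_2)>\ell)=e^{-C\ell^2/2}$, where $C$ is the effective conductance between $A_1$ and $A_2$.

They made two conjectures about the scaling limit of $\delta$. The first [LW, §4.1] says that, in a simply connected domain, the distances to the boundary converge jointly with the outermost sign clusters to the labelled CLE₄ of Werner and Wu [WeWu]. The second [LW, §4.3, item 1] says that, on a bordered Riemann surface, $\delta$ converges to a conformally invariant metric on loop soup clusters, which is determined by the soup and satisfies the continuum form of (LW2).

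The best results I know in this direction are these.

* In simply connected domains, the sign clusters converge to loop soup clusters (Lupu [L2]; Aru, Lupu and Sepúlveda [ALS3]).
* In plane domains, first passage sets converge [ALS2]. With (LW1), this gives convergence in law of the balls around the whole boundary. The connection with labelled CLE₄ was anticipated in [AS].
* Kammerer, Kavvadias, Miller and Tian [KKMT] constructed a conformally invariant metric on CLE₄ in simply connected domains, as a limit of CLE$_\kappa$ graph metrics as $\kappa\downarrow4$. They characterised it and proved that it is determined by the CLE₄, as are the Werner–Wu labels. Sheffield, Watson and Wu had obtained this metric in unpublished work.

These results do not give convergence of $\delta$ between two clusters, even in a disc. They also do not construct a metric when the surface is not simply connected. We do both, without using [KKMT].

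### 1.2 Setting

Let $D$ be one of the following:

* the interior of a compact connected Riemann surface with non-empty border;
* a bounded finitely connected plane domain, no boundary component of which is a point.

Let $H_1,\dots,H_m$ be the components of $\partial D$.

In the first case $\overline D$ embeds in a non-compact Riemann surface $M$. By the Gunning–Narasimhan theorem [GN], there is a locally injective holomorphic map $\pi:M\to\mathbb C$. In the second case take $M=\mathbb C$ and $\pi=\mathrm{id}$. Pull back by $\pi$ the Euclidean metric and the square grid of mesh $2^{-n}$.

For $A\subset\overline D$, let $A^n$ be the union of the sides of the closed grid squares that meet $A$. Our metric graph is $G_n=(\overline D)^n$, with unit resistance on each edge. Let $\phi_n$ be the GFF on $G_n$ that vanishes on $\bigcup_iH_i^n$, and let $\delta_n$ be its pseudo-metric. Travel inside $H_i^n$ costs nothing, so each $H_i^n$ acts as a single boundary vertex.

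Let $\omega_n$ be the loop soup of intensity $1/2$ on $G_n\setminus\bigcup_i H_i^n$. By [L1], we may take $\phi_n^2/2$ to be its occupation field, and its clusters are then the sign clusters of $\phi_n$. Let $\omega$ be the Brownian loop soup of intensity $1/2$ in $D$. Let $\mathcal C$ be the set of closures of its clusters, and put
$$\mathcal X=\mathcal C\cup\{H_1,\dots,H_m\}.$$

Fix any coupling in which $\omega_n\to\omega$ almost surely (see §2). This means that the loops above any fixed diameter converge uniformly, up to parametrisation. Write $\gamma_n$ for the approximation of $\gamma\in\omega$. For $x\in\mathcal C$, choose a loop $\gamma$ of $x$ and let $x_n$ be the closure of the cluster of $\gamma_n$. For $x=H_i$, put $x_n=H_i^n$.

### 1.3 Results

**Theorem 1.** There is a random metric $d$ on $\mathcal X$ with the following properties.

1. For all $x,y\in\mathcal X$ (in any measurable enumeration), $x_n\to x$ in Hausdorff distance and $\delta_n(x_n,y_n)\to d(x,y)$, both in probability.
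2. The metric $d$ is a measurable function of $\mathcal C$ and does not depend on $\pi$. Any conformal map $D\to D'$ almost surely carries it to the corresponding metric for the image loop soup.
3. If $\partial D=B_1\sqcup B_2$, where $B_1$ and $B_2$ are non-empty unions of boundary components, then
$$\mathbb P\big(d(B_1,B_2)>\ell\big)=\exp\Big(-\frac{\ell^2}{2\,\mathrm{ED}(B_1,B_2)}\Big),$$
where $\mathrm{ED}$ is the extremal distance.

**Theorem 2 (Lévy's theorem in the continuum).** Let $D\subset\mathbb C$ be bounded and simply connected.

1. The fields $|\phi_n|-\delta_n(\cdot,(\partial D)^n)$ converge in probability, as distributions, to a zero-boundary GFF $\Psi$ which is a measurable function of $\mathcal C$. For every $t$ outside a deterministic countable set, the first passage set $\mathbb A_{-t}(\Psi)$ almost surely contains the clusters with $d(x,\partial D)\le t$ and is disjoint from the others.
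2. The outer boundaries of the outermost clusters $x$, labelled by $d(x,\partial D)$, form the labelled CLE₄ of Werner and Wu.

This proves the first conjecture above. It proves the second for the graphs $G_n$, with no free (Neumann) part of the boundary.

Counting each boundary component as a point does not affect distances to $\partial D$ or the distance in Theorem 1(3). I do not treat the variant in which paths may not travel along the boundary. In the simply connected case, Theorem 2(2) identifies our distances to the boundary with those of [KKMT]; I do not claim that identification for pairs of loops.

The new ingredient is Theorem 3 in §3. Comparing conditionally independent copies, as we do there, is a familiar strategy from [SS], [GM] and [KKMT].

## 2. Preliminaries

A compact subset of $\overline D$ is *regular* if it is a finite union of continua, none of them a point. A sequence of compact sets is *uniformly regular* if the number of components is bounded and their diameters are bounded below. A set is *$\partial$-saturated* if it contains every $H_i$ that it meets. It is *saturated* if it contains every member of $\mathcal X$ that it meets. Interiors are relative to $\overline D$, and sets converge in Hausdorff distance.

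Fix a countable family $\mathcal O$ of non-empty regular $\partial$-saturated sets such that:

* $\mathcal O$ contains each $H_i$ and is closed under finite unions;
* every non-empty $\partial$-saturated compact set has arbitrarily small neighbourhoods in $\mathcal O$.

For example, take finite unions of small closed discs from a countable base of $D$, the $H_i$, and their closed $1/k$-neighbourhoods for large $k$.

We use the following known facts about the critical soup in a square ([ShW] and [ALS3, Theorems 1–3]).

* **(S1)** The closures of the clusters are pairwise disjoint compact subsets of the open square. Only finitely many have diameter greater than any given $\varepsilon>0$. A fixed point almost surely lies in none of them.
* **(S2)** The metric graph clusters, ordered by decreasing diameter, converge jointly in law to these closures.

### 2.1 Loops and clusters

Say that a loop $\gamma$ *stably encircles* $z$ if, for every $r>0$, there is $r'>0$ such that every loop close enough to $\gamma$ contains a circuit in $B(z,r)$ surrounding $B(z,r')$.

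Planar Brownian motion makes such circuits around its starting point, by scaling and Blumenthal's zero–one law. Hence almost every Brownian loop stably encircles its root. By the strong Markov property, it also stably encircles the first point at which it hits a given compact set. This gives the following lemma.

**Lemma 1.** Let $A$ be a deterministic finite union of connected sets, none of them a point. Almost every Brownian loop $\gamma$ that meets $\overline A$ also meets $A$. Moreover, if $\gamma_n\to\gamma$ and uniformly regular sets $A_n$ converge to $\overline A$, then $\gamma_n$ meets $A_n$ for large $n$.

In the plane, the convergence $\omega_n\to\omega$ in law is due to [LTF]. It carries over to $D$ as follows. The discrete and Brownian rooted loop measures on $D$ are the lifts of the planar ones, restricted to loops whose lift closes up and avoids the boundary. By Lemma 1, this condition is almost surely stable under approximation. So the intensity measures converge on loops above any fixed diameter, and the coupling of §1.2 exists.

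Lemma 1 also shows that two loops of $\omega$ intersect if and only if their approximations do for large $n$. In particular, for large $n$ the set $x_n$ does not depend on which of two given loops of $x$ is chosen.

**Lemma 2.** Let $L\supset\partial D$ be deterministic and regular, and put $U=D\setminus L$. Almost surely, the closures of the clusters of the soup in $U$ are pairwise disjoint compact subsets of $U$. Only finitely many have diameter greater than any given $\varepsilon>0$.

*Proof.* Let $V\subset M$ be a square so small that it contains no component of $L$, and let $V'$ be the concentric square of half the size. Each component of $V\cap U$ is simply connected. Call the clusters of the soup in $V\cap U$ *short*. By (S1) and conformal invariance, their closures are disjoint compact subsets of $V\cap U$.

Only finitely many short clusters have diameter greater than $\varepsilon$. To see this, apply (S1) in a larger square. Each point of $\overline V$ is then the centre of an annulus, of outer radius at most $\varepsilon/3$, which is crossed by a chain of loops with probability less than one. By the BK inequality for Poisson processes [vdB], the number of disjoint crossing chains is almost surely finite. Finitely many of the inner discs cover $\overline V$, which gives the assertion.

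Call a loop in $U$ *long* if it meets $V'$ and is not contained in $V$. There are finitely many long loops.

Let $c$ be a cluster and $w\in\overline c\cap V'$. We claim that $w$ lies on a long loop of $c$ or in the closure of a short cluster contained in $c$. Otherwise $w$ is a limit of distinct short clusters contained in $c$. Their diameters tend to zero, so they eventually lie in $V'$ and must each meet a long loop of $c$. Then $w$ lies on one of these loops, a contradiction.

The claim gives $\overline c\cap V'\subset U$. The long loops are independent of the short clusters. So, by Lemma 1, a long loop that meets the closure of a short cluster meets the cluster itself. Hence distinct clusters have disjoint closures in $V'$.

Finally, a cluster of diameter greater than $\varepsilon$ that meets the middle half of $V'$ contains a long loop or a short cluster of diameter bounded below. There are finitely many of these. Cover $\overline U$ by finitely many such middle halves. ∎

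For $O\in\mathcal O$, define
$$[O]=O\cup\bigcup\{x\in\mathcal C:x\cap O\ne\emptyset\},\qquad [O]_n=\{z\in G_n:\delta_n(O^n,z)=0\}.$$
The set $[O]_n$ is the union of $O^n$ and the closed discrete clusters that meet it. By Lemma 2, $[O]$ is compact, regular and saturated. Lemma 2 for $D\setminus O$ also shows that if $x\in\mathcal C$ meets $O$, then some loop of $x$ meets $O$. Let $\mathcal G_O$ be the σ-field generated by the members of $\mathcal C$ that meet $O$.

**Lemma 3.** Every subsequence has a further subsequence along which, almost surely:

* $x_n\to x$ for all $x\in\mathcal C$;
* $[O]_n\to[O]$ for all $O\in\mathcal O$;
* the loops meeting $[O]_n$ converge to the loops meeting $[O]$.

*Proof.* Let $V$ be a small dyadic square with $\overline V\subset D$. Let $\mathcal C_V$ be the set of closed clusters formed by the loops of $\omega$ contained in $V$. Let $\mathcal C^*$ be a subsequential limit in law, jointly with $\omega$, of the discrete analogue.

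By (S2), $\mathcal C^*$ and $\mathcal C_V$ have the same law. By Lemma 1, each member of $\mathcal C_V$ lies in a member of $\mathcal C^*$. So, for two rational discs, the event that some member meets both is almost surely the same for the two families. By (S1), this forces $\mathcal C^*=\mathcal C_V$. The convergence therefore holds in probability, and we may assume that it holds almost surely for all such $V$.

Let $q_n$ be paths in clusters of $\omega_n$ that converge to a set $q\subset V'$ which is not a point. We claim that $q$ lies in one member of $\mathcal C$. The number of discrete long loops is bounded, and distinct discrete short clusters are disjoint. So any two points of $q_n$ are joined by a chain of boundedly many long loops and short clusters. Along a subsequence, each link converges to a loop of $\omega$, a member of $\mathcal C_V$, or a point. Since the members of $\mathcal C$ are disjoint, the claim follows.

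Next, let discrete clusters $Y_n$ converge to a set $Y$ that meets $D$ and is not a point. Then $Y$ contains a set $q$ as above, and $q\subset y$ for some $y\in\mathcal C$. We show that $Y\subset y$.

Fix $\varepsilon$ small compared with $\operatorname{diam} q$ and $\operatorname{dist}(y,\partial D)$. Take $\eta<\varepsilon$ so small that the members of $\mathcal C$ of diameter at least $\varepsilon$ are more than $2\eta$ apart. By the claim and compactness, for large $n$, every path of diameter $\varepsilon$ in $Y_n$ that stays within $2\varepsilon$ of $y$ lies within $\eta$ of one of these members. Two such paths that intersect are close to the same member. Chaining them from $q_n$ shows that $Y_n$ lies within $\eta$ of $y$. Thus $Y\subset y$.

It follows that every limit of $x_n$ is contained in $x$, and every limit of $[O]_n$ is contained in $[O]$. Lemma 1 gives the reverse inclusions.

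Finally, if $x$ meets $O$, then $x_n\subset[O]_n$ for large $n$, by Lemma 1. Otherwise $x$ is at positive distance from $[O]$. This proves the statement about loops. ∎

### 2.2 Conductances

For non-empty compact sets $K,L\subset\overline D$ with $K\cup L\supset\partial D$, define
$$C(K,L)=\inf\Big\{\int_D|\nabla u|^2:\ u\text{ smooth},\ u=0\text{ near }K,\ u=1\text{ near }L\Big\}.$$
This quantity is symmetric and conformally invariant. It is infinite exactly when $K\cap L\neq\emptyset$. By its definition, it is continuous under decreasing limits of $K$ and $L$. Write $C_n$ for effective conductance in $G_n$.

**Lemma 4.** Let $K_n,L_n\subset G_n$ be disjoint, non-empty and uniformly regular, with each $H_i^n$ contained in one of them. If $K_n\to K$ and $L_n\to L$, then $C_n(K_n,L_n)\to C(K,L)\in(0,\infty]$.

*Proof.* Let $u_n$ equal $0$ on $K_n$ and $1$ on $L_n$, and be harmonic elsewhere. Its energy is $C_n$.

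Suppose $K\cap L=\emptyset$. Restricting test functions to $G_n$ gives $\limsup C_n\le C$. By the discrete Beurling estimate and interior regularity, $u_n$ converges along subsequences to a continuous function $u$ on $\overline D$. This function is $0$ on $K$, is $1$ on $L$, and is harmonic elsewhere. Fatou's lemma gives
$$\int_{D\setminus(K\cup L)}|\nabla u|^2\le\liminf C_n .$$
Compose $u$ with a smooth function that equals $0$ near $0$, equals $1$ near $1$, and has slope at most $1+\varepsilon$. This shows that the integral is at least $C$. The integral is positive, since otherwise the non-constant continuous function $u$ would take only countably many values on the connected set $\overline D$.

Now suppose $z\in K\cap L$. If $z\in H_i$, extend $u_n$ to the whole grid near $z$ by its value on $H_i^n$. Consider concentric square lattice circuits around $z$ with $8j$ edges, for $o(2^n)\le j\le c2^n$. They are disjoint, and each meets both $K_n$ and $L_n$. So each carries energy at least $1/(8j)$, and $C_n\to\infty$. ∎

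### 2.3 The exact formula for a growing ball

For $P,O\in\mathcal O$, write
$$\delta_n(P,O)=\delta_n(P^n,O^n),\qquad B^n_t=\{z:\delta_n(P^n,z)\le t\}.$$

**Lemma 5.** Let $n$ be large and $t\ge0$. On the event $\{\delta_n(P,O)>t\}$, let $N$ be the union of those $H_i\not\subset O$ with $\delta_n(P,H_i)>t$. Condition on $(B_u^n)_{u\le t}$, on $[O]_n$, and on the loops meeting $B^n_t\cup[O]_n$. Then, on this event,
$$\mathbb P\big(\delta_n(P,O\cup N)>t+\ell\mid\cdot\big)=\exp\Big(-\tfrac{\ell^2}2C_n(B^n_t,[O]_n\cup N^n)\Big),\tag{1}$$
$$\mathbb P\big(\delta_n(P,O)>t+\ell\mid\cdot\big)\ge\exp\Big(-\tfrac{\ell^2}2C_n(B^n_t\cup N^n,[O]_n)\Big).\tag{2}$$
Moreover, for some $c=c(P,O)>0$,
$$\mathbb P\big(\delta_n(P,O)>(m+1)\ell\big)\le(m+1)e^{-c\ell^2}.\tag{3}$$

*Proof.* The set $S=B^n_t\cup[O]_n$ is a stopping set for the Poisson process $\omega_n$. Indeed, for an open set $W$, the event $S\subset W$ is determined by the loops meeting $W$. So, under the conditioning, the loops avoiding $S$ form a soup in its complement. No loop meeting $S$ leaves $S$, since $\delta_n$ vanishes along loops. Thus, outside $S$, the field $|\phi_n|$ is the absolute value of a zero-boundary GFF.

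Local time is continuous along paths, so
$$\delta_n(P,O\cup N)=t+\delta_n(B^n_t,[O]_n\cup N^n),$$
$$\delta_n(P,O)\ge t+\delta_n(B^n_t\cup N^n,[O]_n).$$
Now (LW2) gives (1) and (2).

By Lemma 4 and compactness, the conductance in (1) is bounded below by a positive constant. Suppose $\delta_n(P,O)>(m+1)\ell$. Then the ball absorbs no boundary component during at least one of the intervals $(j\ell,(j+1)\ell]$, $0\le j\le m$. Applying (1) with $t=j\ell$ gives (3). ∎

## 3. The uniqueness theorem

Let $(K_t)_{t\ge0}$ be an increasing family of random compact subsets of $\overline D$, coupled with $\mathcal C$, such that $K_t=\bigcap_{u>t}K_u$. For compact $A$, put
$$\tau(A)=\inf\{t:K_t\cap A\ne\emptyset\}.$$
Then $\tau(A)>t$ if and only if $K_t\cap A=\emptyset$.

We call $K$ a *ball process from $P\in\mathcal O$* if the following hold for all $O\in\mathcal O$, $t\ge0$ and $\ell>0$.

* **(A1)** $K_0=[P]$, each $K_t$ is saturated, and $\mathbb E\tau(O)<\infty$.
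* **(A2)** For bounded measurable $F$, the variable $\mathbb E\big[F((K_u)_{u\le t})\mathbf 1_{K_t\subset\operatorname{int}O}\mid\mathcal C\big]$ is $\mathcal G_O$-measurable.
* **(A3)** On $\{K_t\cap O=\emptyset\}$, let $N$ be the union of the $H_i$ outside $K_t\cup O$. On this event, conditionally on $\mathcal G_O$ and $(K_u)_{u\le t}$,
$$\mathbb P(\tau(O\cup N)>t+\ell\mid\cdot)=e^{-\ell^2C(K_t,[O]\cup N)/2},$$
$$\mathbb P(\tau(O)>t+\ell\mid\cdot)\ge e^{-\ell^2C(K_t\cup N,[O])/2}.$$

**Theorem 3.** Let $K$ and $K'$ be ball processes from $P$ and $Q$, conditionally independent given $\mathcal C$. Let $\tau$ and $\tau'$ be their hitting times. Then $\tau(Q)=\tau'(P)$ almost surely.

The idea is to study the boundary of the region $\{(t,s):K_t\cap K'_s=\emptyset\}$. Near this curve, the horizontal and vertical distances to it are governed by the same conductance. We show that this forces its slope to be $-1$.

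*Proof.* Put $a(s)=\tau(K'_s)$ and $b(t)=\tau'(K_t)$. These functions are non-increasing, and
$$K_t\cap K'_s=\emptyset\iff t<a(s)\iff s<b(t).\tag{4}$$
By (A1), $a(0)=\tau(Q)$ and $b(0)=\tau'(P)$, and both are integrable.

**Step 1: each process can serve as an obstacle for the other.** Let $\mathcal H_{t,s}$ be generated by $(K_u)_{u\le t}$ and $(K'_v)_{v\le s}$. On the event (4), let $N_{t,s}$ be the union of the $H_i$ outside $K_t\cup K'_s$, and put
$$C_{t,s}=C(K_t\cup N_{t,s},K'_s)<\infty.$$
We claim that, on this event,
$$\mathbb P\big(a(s)>t+\ell\mid\mathcal H_{t,s}\big)\ge e^{-\ell^2C_{t,s}/2},\tag{5}$$
$$\mathbb P\big(b(t)\wedge\tau'(N_{t,s})>s+\ell\mid\mathcal H_{t,s}\big)= e^{-\ell^2C_{t,s}/2}.\tag{6}$$

Choose neighbourhoods $O_k\in\mathcal O$ that decrease to $K'_s$, measurably in $K'_s$. Let $F\ge0$ and $F'\ge0$ be bounded functions of $(K_u)_{u\le t}$ and of $(K'_v)_{v\le s}$ respectively. For $O\in\mathcal O$, with $N$ as in (A3), set
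$$Z_O=F\,\mathbf 1_{K_t\cap O=\emptyset}\Big(\mathbf 1_{K_{t+\ell}\cap O=\emptyset}-e^{-\ell^2C(K_t\cup N,[O])/2}\Big).$$
This is a function of $(\mathcal C,K)$. Conditional independence gives
$$\mathbb E\big[F'\mathbf 1_{O_k=O}Z_O\big]=\mathbb E\big[\mathbb E[F'\mathbf 1_{O_k=O}\mid\mathcal C]\,Z_O\big].$$
The inner conditional expectation is $\mathcal G_O$-measurable, by (A2) for $K'$. So the right side is non-negative, by (A3) for $K$. Summing over $O$ gives $\mathbb E[F'Z_{O_k}]\ge0$.

A cluster that meets every $O_k$ meets $K'_s$, and is therefore contained in it. Hence $[O_k]\downarrow K'_s$. As $k\to\infty$, the indicators and the set $N$ stabilise by compactness, and the conductance converges to $C_{t,s}$. Dominated convergence proves (5).

The same argument proves (6): exchange the roles of $K$ and $K'$, and use the equality in (A3).

**Step 2: the logarithm of the slope has non-negative mean.** Since $a$ is monotone, $q(s)=-\frac{d}{ds}a(s)\ge0$ exists almost everywhere, and $\int_0^\infty q(s)\,ds\le a(0)$. By Fubini's theorem, for almost every deterministic $s$, the variable $q(s)$ exists almost surely and is integrable.

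Fix such an $s$, and let $E=\{a(s)>0\}=\{s<b(0)\}$. We prove that
$$\mathbb E[\log q(s);E]\ge0.\tag{7}$$

For $j\ge1$, let $\eta=j^{-2}$. Let $\theta_j$ be the first $t\in\{0,\eta,2\eta,\dots\}$ at which either $t\ge a(s)$ or $C_{t,s}\ge j$. This is a finite stopping time for $(\mathcal H_{t,s})_t$. Put $E_j=\{\theta_j<a(s)\}\subset E$. By (5), summing over grid points $t$,
$$\mathbb P(E\setminus E_j)\le\sum_t\mathbb P\big(t<a(s)\le t+\eta,\ C_{t,s}<j\big)\le\frac{j\eta^2}2\Big(1+\frac{\mathbb Ea(0)}\eta\Big)\longrightarrow0.$$

On $E_j$, define
$$c_j=C_{\theta_j,s}\ge j,\qquad X_j=a(s)-\theta_j,\qquad Y_j=\big(b(\theta_j)\wedge\tau'(N_{\theta_j,s})\big)-s.$$
Let $\xi$ be a Rayleigh variable, so that $\mathbb P(\xi>r)=e^{-r^2/2}$. By (5) and (6), conditionally on $E_j$:

* $\sqrt{c_j}\,Y_j$ has the law of $\xi$;
* $\sqrt{c_j}\,X_j$ stochastically dominates $\xi$.

In particular, $Y_j\mathbf 1_{E_j}\to0$ in probability.

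After time $s$, the process $K'$ needs a positive time to reach a new boundary component, and this time does not depend on $j$. Therefore
$$\mathbb P\big(E_j,\ Y_j\ne b(\theta_j)-s\big)\to0.$$
When $Y_j=b(\theta_j)-s$, relation (4) gives $a(s+Y_j)\le\theta_j$, and hence
$$\frac{X_j}{Y_j}\le\frac{a(s)-a(s+Y_j)}{Y_j}.$$
So there is a deterministic subsequence along which, almost surely on $E$, the events $E_j$ eventually hold and $\limsup_j X_j/Y_j\le q(s)$.

For $R>1$, put
$$W_j=\mathbf 1_{E_j}\Big(\log\big(R\wedge\sqrt{c_j}X_j\big)-\log\big(\sqrt{c_j}Y_j\big)\Big).$$
The two distributional statements above show that $(W_j)$ is bounded in $L^2$, and that
$$\mathbb EW_j\ge\mathbb E\log(R\wedge\xi)-\mathbb E\log\xi.$$
Along the subsequence, $\limsup_jW_j\le\mathbf 1_E\log q(s)$. The reverse Fatou lemma for uniformly integrable variables gives
$$\mathbb E[\log q(s);E]\ge\mathbb E\log(R\wedge\xi)-\mathbb E\log\xi.$$
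Letting $R\to\infty$ proves (7).

**Step 3: conclusion.** By (7),
$$\mathbb Ea(0)\ge\mathbb E\int_0^{b(0)}q(s)\,ds\ge\mathbb Eb(0)+\mathbb E\int_0^{b(0)}\big(q(s)-1-\log q(s)\big)\,ds.$$
The last integrand is non-negative, so $\mathbb Ea(0)\ge\mathbb Eb(0)$. Exchanging $K$ and $K'$ gives the reverse inequality.

The last integral therefore vanishes, and $q=1$ almost everywhere on $(0,b(0))$. This gives $a(0)\ge b(0)$ almost surely. Since the means are equal, $a(0)=b(0)$. ∎

## 4. Subsequential limits are ball processes

**Proposition 6.** Fix $P\in\mathcal O$. Every subsequence has a further subsequence along which
$$\big(\omega,(\delta_n(P,O))_{O\in\mathcal O}\big)\longrightarrow\big(\omega,(\tau(O))_{O\in\mathcal O}\big)\quad\text{in law},$$
where $\tau$ denotes the hitting times of a ball process from $P$.

*Proof.* By (3), we may assume that the $\delta_n(P,O)$ converge in law, jointly with $\omega_n$, to integrable limits $\rho(O)$. Choose a countable dense set $T\subset(0,\infty)$ containing no atom of any $\rho(O)$.

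For $O\supset P$, let $B_t^{n,O}$ be the ball around $P^n$ defined using only paths in $O^n$. Extract again and use Skorokhod's representation. We may then assume that the preceding convergences and those of Lemma 3 hold almost surely, and that
$$B^n_t\to\widehat K_t,\qquad B_t^{n,O}\to\widehat K_t^O\qquad(t\in T).$$
Define $K_t=\bigcap_{u\in T,\,u>t}\widehat K_u$.

*Hitting times.* Fix $t\in T$. On $\{\rho(O)>t\}$, let $N$ be the union of the $H_i\not\subset O$ with $\rho(H_i)>t$.

Test (1) and (2) against non-negative bounded continuous functions of the balls up to time $t$, of $N$, and of the loops meeting $[O]_n$. By Lemmas 3 and 4, both relations pass to the limit when $t+\ell$ is not an atom, and then for all $\ell$ by right-continuity. Thus, on $\{\rho(O)>t\}$, given $\mathcal G_O$, $N$ and $(\widehat K_u)_{u\le t}$,
$$\begin{aligned}\mathbb P(\rho(O\cup N)>t+\ell\mid\cdot)&=e^{-\ell^2C(\widehat K_t,[O]\cup N)/2},\\ \mathbb P(\rho(O)>t+\ell\mid\cdot)&\ge e^{-\ell^2C(\widehat K_t\cup N,[O])/2}.\end{aligned}\tag{8}$$

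On this event $\rho(O\cup N)>t$. Letting $\ell\downarrow0$ in the first line shows that its conductance is finite. Therefore
$$\rho(O)>t\quad\Longrightarrow\quad\widehat K_t\cap[O]=\emptyset.\tag{9}$$
Conversely, $\rho(O)<t$ clearly implies that $\widehat K_t$ meets $O$. Hence $\tau(O)=\rho(O)$.

*Proof of (A1).* If $\widehat K_t$ meets $H_i$, then $\rho(H_i)<t$ by (9), and so $H_i\subset\widehat K_t$.

Suppose that $x\in\mathcal C$ is not contained in $\widehat K_t$. Choose $O$ meeting $x$ and disjoint from $\widehat K_t$. Then $\rho(O)>t$, and (9) shows that $\widehat K_t$ misses $[O]\supset x$. So every $\widehat K_t$ is saturated, and hence so is every $K_t$.

Lemma 3 gives $K_0\supset[P]$. If $O\cap[P]=\emptyset$, then the conductance in (2) with $t=0$ has a finite limit, and so $\rho(O)>0$ almost surely on this event. Every point outside $[P]$ lies in such an $O$. Thus $K_0=[P]$.

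*Proof of (A3).* For $t\in T$, the set $N$ and the event $\{\rho(O)>t\}$ are determined by $\widehat K_t$, by the above. For general $t$, apply (8) at times $t_j\in T$ decreasing to $t$. The sets $\widehat K_{t_j}$ decrease to $K_t$ and the sets $N$ stabilise. So the conductances converge, and (A3) follows.

*Proof of (A2).* We may assume that $P\subset\operatorname{int}O$. If either $\widehat K_v$ or $\widehat K^O_v$ lies in $\operatorname{int}O$, then for large $n$ no path from $P^n$ of $\delta_n$-length at most $v$ leaves $O^n$. The two families of balls then agree up to time $v$. Consequently
$$F((K_u)_{u\le t})\mathbf 1_{K_t\subset\operatorname{int}O}$$
is a function of $\widehat K^O$.

The process $B^{n,O}$ is determined by the loops meeting $O^n$, and these are independent of the other loops. By Lemma 1, it follows that $\widehat K^O$ and the loops meeting $O$ are jointly independent of the loops avoiding $O$.

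Reveal $\widehat K^O$ and the loops meeting $O$. Then reveal the loops meeting those loops, and so on. The loops never revealed form a Poisson process of loops avoiding $O$ and all the revealed loops. By Lemmas 1 and 2, this is a loop soup in $D\setminus[O]$.

So, given $\mathcal G_O$, the remaining members of $\mathcal C$ are independent of $\widehat K^O$. This proves (A2). ∎

## 5. Proof of Theorem 1

**Distances between deterministic sets.** Fix $P,Q\in\mathcal O$. By Proposition 6, there is a ball process $K'$ from $Q$. Couple any ball process $K$ from $P$ with it, conditionally independently given $\mathcal C$. By Theorem 3, $\tau(Q)=\tau'(P)$.

Two variables that are equal and conditionally independent given $\mathcal C$ are functions of $\mathcal C$. Hence there is a $\mathcal C$-measurable variable $\rho(P,Q)$ such that $\tau(Q)=\rho(P,Q)$ for *every* ball process from $P$. The hitting times of the sets in $\mathcal O$ determine $K$. So the ball process from $P$ is unique and is a function of $\mathcal C$.

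By Proposition 6, $(\omega,\delta_n(P,Q))$ converges in law to $(\omega,\rho(P,Q))$. The second coordinate of the limit is a function of the first, so
$$\delta_n(P,Q)\to\rho(P,Q)\quad\text{in probability}.\tag{10}$$

**Distances between clusters.** Work along a subsequence on which (10) and Lemma 3 hold almost surely for all $P,Q$. Let $x\neq y$ be members of $\mathcal X$.

If $P$ meets $x$ and $Q$ meets $y$, then $x_n$ meets $P^n$ and $y_n$ meets $Q^n$ for large $n$. Hence
$$\delta_n(P,Q)\le\delta_n(x_n,y_n).\tag{11}$$

For suitable $P$ and $Q$ this is an equality. If $x=H_i$, take $P=H_i$. Otherwise take a loop $\gamma$ of $x$ and a point $z\in\gamma$ that it stably encircles. Choose a neighbourhood $P\in\mathcal O$ of $z$ so small that, for large $n$, a small circuit of $\gamma_n$ surrounds $P^n$. Choose $Q$ in the same way for $y$, with all these circuits small compared with the Euclidean distance between $x$ and $y$.

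Every path from $P^n$ to $Q^n$ then meets both $x_n$ and $y_n$. So equality holds in (11) for large $n$. We conclude that
$$\delta_n(x_n,y_n)\longrightarrow d(x,y):=\max\{\rho(P,Q):\ P\cap x\ne\emptyset,\ Q\cap y\ne\emptyset\}<\infty.\tag{12}$$
Every subsequence has a further subsequence of this kind. Together with Lemma 3, this proves (1) of the theorem.

Set $d(x,x)=0$. Symmetry and the triangle inequality pass to the limit. For positivity, choose $P\supset x$ so small that $[P]$ misses $y$, and then choose $Q\supset y$ disjoint from $[P]$. By (A1), $d(x,y)\ge\rho(P,Q)>0$. So $d$ is a metric.

**Measurability and conformal invariance.** Formula (12) shows that $d$ is a function of $\mathcal C$. As a limit of $\delta_n$, it does not depend on the choice of $\mathcal O$.

A conformal map $D\to D'$ extends to a homeomorphism once each boundary component is collapsed to a point. It therefore carries $\mathcal O$ (chosen as in the example in §2) to an admissible family for $D'$. It preserves the law of the soup and the conductances, and hence (A1)–(A3). By uniqueness it carries ball processes to ball processes, and by (12) it preserves $d$. Applying this to the identity map, with two choices of $\pi$, shows that $d$ does not depend on $\pi$. This proves (2).

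**The distance formula.** Apply (A3) with $P=B_1$, $O=B_2$ and $t=0$. Here $N=\emptyset$ and $[B_i]=B_i$. Also $d(B_1,B_2)=\rho(B_1,B_2)$ and $C(B_1,B_2)=1/\mathrm{ED}(B_1,B_2)$. This proves (3). ∎

## 6. Proof of Theorem 2

We normalise the GFF as in [LW], so that the height gap is $2\lambda=\sqrt{\pi/2}$. We use the following known results.

**First passage sets** ([ALS1, Theorems 4.3 and 5.1, Proposition 4.5] and [ALS2, Proposition 4.7]). For a zero-boundary GFF $\Psi$, the set $\mathbb A_{-t}\supset\partial D$ is the unique local set for which
$$\Psi=\nu_t-t+\Psi^t,\tag{13}$$
where $\nu_t$ is a positive measure on the set and $\Psi^t$ is, conditionally, a zero-boundary GFF in its complement. The sets $\mathbb A_{-t}$ are functions of $\Psi$ and increase with $t$. The measure $\nu_t$ is a Minkowski content of $\mathbb A_{-t}$, and so is a function of that set. Metric graph GFFs and their first passage sets converge jointly in law to $(\Psi,\mathbb A_{-t})$.

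**Labelled CLE₄** ([WeWu], [WaWu, Theorem 1.2.2] and [AS, §6]). This is a CLE₄ whose loops $\Gamma$ carry distinct labels $t_\Gamma$. Given the loops with labels at most $t$, the remaining loops, with labels $t_\Gamma-t$, form independent labelled CLE₄'s in the unexplored components. If the $\phi_\Gamma$ are independent zero-boundary GFFs inside the loops, then
$$\sum_\Gamma\mathbf 1_{\operatorname{Int}\Gamma}\,(\phi_\Gamma+2\lambda-t_\Gamma)\tag{14}$$
is a zero-boundary GFF. As in [LW], this fixes the normalisation of the labels.

*Proof of (1).* Let $K$ be the ball process from $\partial D$, and let $\psi_n=|\phi_n|-\delta_n(\cdot,(\partial D)^n)$. By (LW1), $\psi_n$ is a GFF whose first passage sets are the balls $B^n_t$.

Include $\psi_n$ in the extraction of Proposition 6, and call its limit $\Psi$. Then $\widehat K_t=\mathbb A_{-t}(\Psi)$ for $t\in T$. By monotonicity, for each $t>0$, almost surely
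$$\overline{\textstyle\bigcup_{u<t}K_u}\subset\mathbb A_{-t}(\Psi)\subset K_t.\tag{15}$$
An increasing process of compact sets has at most countably many fixed discontinuities. So $\mathbb A_{-t}(\Psi)=K_t$ almost surely, for all $t$ outside a countable set that depends only on the law of $K$.

By (12) and saturation, $d(x,\partial D)=\tau(x)$. So $K_t$ contains $x$ if $d(x,\partial D)\le t$, and misses $x$ otherwise.

The connected sets $K_t$ contain $\partial D$ and eventually meet every disc in $D$. By the Beurling estimate, the Green function of $D\setminus K_t$ tends to zero off the diagonal. Dominated convergence in (13) now gives, for each test function $f$,
$$(\Psi,f)=\lim_{t\to\infty}(\nu_t-t,f)\quad\text{in }L^2.$$
Take $t$ outside the exceptional set. The right side is then a function of $K$, hence of $\mathcal C$, and it does not depend on the subsequence. As in (10), we get $\psi_n\to\Psi$ in probability.

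*Proof of (2).* Enlarge the probability space so that $\Psi$ has the representation (14).

Fix a rational $t$ and explore the loops with labels at most $t$. By the Markov property, the field in each unexplored component is a GFF with boundary value $-t$. Inside each explored loop $\Gamma$, add the first passage set of $\phi_\Gamma$ of level $-(2\lambda+t-t_\Gamma)$. The resulting closed set is a local set satisfying (13), so it equals $\mathbb A_{-t}(\Psi)$. With (15), this gives
$$\Gamma\subset K_t\ \text{ for }t\ge t_\Gamma,\qquad \operatorname{Int}\Gamma\cap K_t=\emptyset\ \text{ for }t<t_\Gamma.\tag{16}$$

Fix $z\in D$. Let $x$ be the outermost cluster surrounding $z$, and put $r=d(x,\partial D)$. By (16):

* if $t_\Gamma>r$, then $x$ misses $\operatorname{Int}\Gamma$;
* if $t_\Gamma<r$, then $x$ misses $\Gamma$, so it either lies in $\operatorname{Int}\Gamma$ or misses it.

At most one loop has label $r$. Hence $x$ meets the interior of at most one loop.

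The CLE₄ carpet has Hausdorff dimension less than $2$ [SSW]. Every non-empty relatively open subset of $x$ contains a Brownian arc, and so has dimension $2$. Thus the points of $x$ lying in interiors of loops are dense in $x$. It follows that $x\subset\overline{\operatorname{Int}\Gamma}$ for a single loop $\Gamma$, and that $x$ meets $\operatorname{Int}\Gamma$.

This loop $\Gamma$ surrounds $z$. By [ShW], the outer boundary of $x$ has the same law as $\Gamma$, namely that of the CLE₄ loop around $z$. The two Jordan domains are nested and have the same expected area, so they coincide almost surely.

Finally, $\Gamma\subset x\cap K_{t_\Gamma}$ gives $t_\Gamma\ge r$. Since $x\subset K_r$ meets $\operatorname{Int}\Gamma$, (16) gives $t_\Gamma\le r$. Applying this to a countable dense set of points $z$ completes the proof. ∎

Theorems 1(2) and 2(2) together show that the Werner–Wu labels are determined by the loop soup clusters. In view of Theorem 2(2), this also follows from the measurability theorem of [KKMT].
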